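# The Distributed Complexity of Edge Coloring with $(2+\varepsilon)\Delta$ Colors

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many rounds it takes to color the edges of an $n$-node network of maximum degree $\Delta$ with $(2+\varepsilon)\Delta$ colors. We prove three results.

1. Our main result is that, for every fixed $\varepsilon>0$, the problem can be solved deterministically in $O(\log^* n)$ rounds of the CONGEST model, with no dependence on $\Delta$. The best published bound for any palette of size $O(\Delta)$ was $O(\log^{12}\Delta+\log^* n)$ [Balliu, Brandt, Kuhn, Olivetti, PODC 2022]. The constant $2$ cannot be lowered.
2. We show that the running time is optimal among deterministic algorithms for every $2\le\Delta\le n^{1/\log\log n}$. Linial's lower bound gives this only for very slowly growing $\Delta$.
3. In $O(\log^* n)$ rounds, we color the edges of rank-$r$ hypergraphs with $(r+\varepsilon)\Delta$ colors for fixed $r$, and with $O(r^2\log r\cdot\Delta)$ colors for arbitrary $r$.

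## 1 Introduction

The theory of locality asks how much of a network a node must see before it can commit to its output. Four problems have served as its benchmarks: maximal independent set, maximal matching, vertex coloring, and edge coloring. With the greedy number of colors, all four have complexity $\Theta(\log^* n)$ on constant-degree graphs [17, 19]. Here $\log^* n$ counts the logarithms needed to bring $n$ down to at most $1$.

Much less is understood when the maximum degree $\Delta$ grows. For maximal independent set and maximal matching, a dependence on $\Delta$ is unavoidable [3]. Very recently, Balliu, Brandt, d'Amore, Kashyap, Kuhn, and Maus [2] proved the same for vertex coloring: $O(\Delta)$ colors cannot be reached in $o(\log\Delta/\log\log\Delta)+O(\log^* n)$ rounds. For edge coloring, the question remained open.

**Below $\Delta^2$ colors.** Linial's algorithm [17] colors the edges with $O(\Delta^2)$ colors in $O(\log^* n)$ rounds. At the other end, $2\Delta-1$ colors suffice for a sequential greedy algorithm, while $2\Delta-2$ colors require $\Omega(\log_\Delta n)$ rounds deterministically and $\Omega(\log_\Delta\log n)$ rounds with randomness [9]. We ask how close to the greedy palette one can get in $O(\log^* n)$ rounds.

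### 1.1 Main Contribution: Edge Coloring in $O(\log^* n)$ Rounds

A long line of work has reduced the dependence on $\Delta$. Omitting an additive $O(\log^* n)$, the deterministic bounds include:

1. $O(\Delta)$ rounds for $2\Delta-1$ colors [20];
2. $O(\Delta^{\varepsilon})$ rounds for $O(\Delta)$ colors, and $O(\log\Delta)$ rounds for $O(\Delta^{1+\varepsilon})$ colors [6];
3. $2^{O(\sqrt{\log\Delta})}$ rounds [16], and then $(\log\Delta)^{O(\log\log\Delta)}$ rounds [5], for $2\Delta-1$ colors;
4. $O(\log^{12}\Delta)$ rounds for $2\Delta-1$ colors in LOCAL and for $(8+\varepsilon)\Delta$ colors in CONGEST [4].

We remove the dependence entirely, for every palette that exceeds the greedy one by a constant factor.

**Theorem 1.1** (Informal version of Theorem 3.6). *For every fixed $\varepsilon>0$, a $(2+\varepsilon)\Delta$-edge coloring can be computed deterministically in $O(\log^* n)$ rounds of CONGEST. The hidden constant does not depend on $\Delta$.*

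With the lower bounds of [9, 17, 19], this gives a sharp threshold.

**Corollary 1.2.** *Fix $c>1$. As a function of $n$, the complexity of $\lceil c\Delta\rceil$-edge coloring is*

1. *$\Theta(\log^* n)$, deterministic and randomized, if $c>2$;*
2. *$\Omega(\log n)$ deterministic and $\Omega(\log\log n)$ randomized, if $c<2$.*

In contrast, deterministic $O(\Delta)$-vertex coloring needs $\Omega(\sqrt{\log n/\log\log n})$ rounds [2]. Theorem 1.1 shows that this lower bound does not extend to line graphs.

**Our method, in a nutshell.** Round elimination [8] maps a problem to a problem that is one round easier and whose labels are families of sets of the old labels. It is mostly used for lower bounds. Grunau, Rozhoň, and Brandt [15] used it to construct algorithms. They apply it repeatedly, show by a probabilistic argument that the last problem is trivial, and lift the trivial solution back along the sequence. Their result is a gap theorem on constant-degree trees. We follow the same plan for edge coloring with unbounded degree.

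After one elimination step, edge coloring becomes the following problem. Each half-edge gets a family of color sets. Any two sets from the two sides of an edge must intersect, and each node must be able to pick pairwise disjoint sets from its families.

Give each edge a short list of colors, and let both of its families consist of the majorities of that list. The edge condition then holds automatically. By Hall's theorem, the node condition holds if the lists at the node expand well. From $K\Delta$ colors, one can form $2^{\Omega(K)}\Delta$ random lists such that *any* $\Delta$ of them expand. Hence a $2^{\Omega(K)}\Delta$-edge coloring solves the eliminated version of $K\Delta$-edge coloring without communication. After about $\log^* n$ steps, the palette is large enough to hold the identifiers.

This works for a large constant $K$. To reach $2+\varepsilon$, we split the edges into constantly many classes of small degree and color one class after another. The colors used earlier act as input labels. As in [15], we carry the inputs along the problem sequence.

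**Further related work.** With randomness, $O(\log^* n)$ rounds were known to suffice when $\Delta$ is at least polylogarithmic in $n$ [10]. Deterministic algorithms with running time polylogarithmic in $n$ include those of [14] for $(2+\varepsilon)\Delta$ colors and of [7] for $2\Delta-1$ colors in CONGEST.

Several of our ingredients have earlier sources. Iterated color reduction by set systems is due to Linial [17], and families of color sets are used for list coloring in [13, 18]. Combining intersecting majorities with an expanding assignment of resources goes back to the shared-memory simulation of Upfal and Wigderson [25]. The way we track forbidden colors through a tower of samplers parallels protocols for leader election and random selection [23, 24].

### 1.2 A Lower Bound for Large Degrees

Linial's lower bound is proved on cycles, and it weakens as the palette grows. For $\Delta\ge\log n$ it gives only a constant. We show that the larger palette does not make the problem easier.

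**Theorem 1.3** (Informal version of Theorem 4.1). *For every $2\le\Delta\le n^{1/\log\log n}$, deterministic $O(\Delta)$-edge coloring needs $\Omega(\log^* n)$ rounds in LOCAL.*

**Our method, in a nutshell.** We encode the labels of the eliminated problems as monotone Boolean functions of color sets. After each step, we approximate each function by one that depends on few colors, using the sunflower closure from monotone circuit complexity [21, 22]. We handle identifiers by working inside a fixed graph of high girth, as in [1].

### 1.3 Speedup in Hypergraphs

The algorithm does not need an edge to have only two endpoints.

**Theorem 1.4** (Informal version of Theorem 5.1). *In $O(\log^* n)$ rounds, the edges of a hypergraph of rank $r$ and maximum degree $\Delta$ can be colored with $(r+\varepsilon)\Delta$ colors if $r$ and $\varepsilon$ are fixed, and with $O(r^2\log r\cdot\Delta)$ colors for arbitrary $r$.*

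This yields a distance-2 coloring with $O(\Delta^3\log\Delta)$ colors in $O(\log^* n)$ rounds. Linial's algorithm uses $O(\Delta^4)$ colors.

### 1.4 The Greedy Palette

Our running time is polynomial in $1/\varepsilon$, so we do not settle the boundary case.

**Question 1.5.** Can a $(2\Delta-1)$-edge coloring be computed in $O(\log^* n)$ rounds for all $\Delta$?

We also use the unbounded local computation that both models allow, since the nodes find our lists by exhaustive search.

### 1.5 Organization of the Paper

Section 2 defines the setting and constructs the lists. Section 3 gives the algorithm and proves Theorem 1.1. Sections 4 and 5 prove Theorems 1.3 and 1.4.

## 2 Preliminaries

We write $[m]=\{1,\dots,m\}$, and logarithms are binary. A hypergraph has *rank* at most $r$ if every edge contains at most $r$ nodes. Graphs are simple, while hypergraphs may have parallel edges. A reader interested only in Theorem 1.1 may take $r=2$ throughout.

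A *half-edge* is a pair $h=(v,e)$ with $v\in e$. We put $\deg(e)=\sum_{v\in e}(\deg(v)-1)$. An edge coloring is *proper* if edges that share a node have different colors.

### 2.1 Models and Problems

**Definition 2.1** (LOCAL and CONGEST). The $n$ nodes of a network have unique identifiers from a polynomial range. They know $n$, this range, and the parameters of the problem, including an upper bound $\Delta$ on the degree. In each synchronous round, every node performs arbitrary computation and sends a message to each neighbor. Messages are unbounded in LOCAL and have $O(\log n)$ bits in CONGEST. For a hypergraph, the network is its incidence graph.

We count time in *exchanges*. In an exchange, every node sends a message to each incident edge, and every edge replies to its nodes. This takes two rounds in an incidence graph. In a graph it takes one round, because the endpoints can swap their messages and both compute the reply.

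After one preliminary exchange, the nodes of each edge $e$ know their order by identifier. They also know a unique edge identifier $\mathrm{id}(e)\in[N]$, where $N=\operatorname{poly}(n)$. In a graph, $\mathrm{id}(e)$ encodes the identifiers of the two endpoints. Target palettes always have size at most $\operatorname{poly}(n)$.

**Definition 2.2** (Edge coloring with forbidden colors). Let $X=(X_h)$ assign a set $X_h\subseteq[m]$ to each half-edge $h=(v,e)$, known to $v$. The problem $\Pi(m,X)$ asks for a proper edge coloring with colors from $[m]$ in which the color of each edge $e$ lies outside $X_{v,e}$ for all $v\in e$. The edge and all of its nodes must learn its color.

### 2.2 Expanding Words

It is convenient to represent lists as words, in which letters may repeat. Suppose that each $a\in[m']$ has a word $w(a)\in[m]^s$, and fix an integer $\ell$. For $Y\subseteq[m]$, we call $a$ *$Y$-heavy* if more than $(|Y|/m+1/\ell)s$ positions of $w(a)$ carry a letter from $Y$.

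**Lemma 2.3.** *Let $\ell\ge8$ and $\lambda,D,C$ be positive integers with*
$$2^\lambda\ge120\,\ell^2\lambda\qquad\text{and}\qquad C\ge8\ell^2\lambda D. \tag{2.1}$$
*Let $q\ge1$ be an integer, and let $m=Cq$, $s=\ell\lambda q$, and $m'\le C2^q$. Then there are words $w(a)\in[m]^s$, for $a\in[m']$, with the following properties.*

1. *For every $A\subseteq[m']$ with $|A|\le D$, the words $w(a)$ with $a\in A$ together contain at least $(1-1/\ell)s|A|$ distinct letters.*
2. *If $\lambda\ge\ell^2$, then for every $Y\subseteq[m]$, at most $m/\ell$ elements of $[m']$ are $Y$-heavy.*

*Proof.* Choose all letters independently and uniformly. We write $\mathrm e$ for Euler's number.

Fix a set $A$ of size $i$, where $1\le i\le D$, and reveal its $si$ letters one at a time. Given the past, each letter repeats an earlier one with probability at most $si/m$. If $A$ violates property 1, then there are at least $si/\ell=\lambda qi$ repeats. This has probability at most
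$$\binom{si}{si/\ell}\Big(\frac{si}{m}\Big)^{si/\ell}\le x^{\lambda qi},\qquad\text{where } x=\frac{\mathrm e\ell si}{m}=\frac{\mathrm e\ell^2\lambda i}{C}<\frac12 .$$
There are at most $(\mathrm em'/i)^i\le(\mathrm e^2\ell^2\lambda2^q/x)^i$ sets of size $i$. So the probability that one of them violates property 1 is at most
$$\big(\mathrm e^2\ell^2\lambda\,2^q x^{\lambda q-1}\big)^i\le\big(4\mathrm e^2\ell^2\lambda\,2^{-\lambda}\big)^i\le4^{-i}.$$
The sum over $i$ is at most $1/3$.

Now suppose that $\lambda\ge\ell^2$. By Hoeffding's inequality, a fixed $a$ is $Y$-heavy with probability at most $\mathrm e^{-2s/\ell^2}\le \mathrm e^{-2\ell q}$. Let $k=\lfloor m/\ell\rfloor+1$, so that $m<\ell k$ and $m'/k\le\ell2^q$. The probability that some $Y$ has $k$ heavy elements is at most
$$2^m\binom{m'}{k}\mathrm e^{-2\ell qk}\le\big(2^\ell\cdot \mathrm e\ell2^q\cdot \mathrm e^{-2\ell q}\big)^k\le\big(2\mathrm e\ell\,(2/\mathrm e^{2})^\ell\big)^k\le\frac14 .$$
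Since $1/3+1/4<1$, the desired words exist. ∎

The words depend only on the numerical parameters. All nodes use the lexicographically first valid choice, so they agree on it without communication.

We will use two values of $\lambda$. The first is $\lambda=\ell^2$. The second is
$$\lambda_\ell=4\lceil\log\ell\rceil+14 .$$
Both satisfy the first inequality of (2.1) when $\ell\ge8$. For $\lambda_\ell$, this follows by multiplying $2^{\lambda_\ell/2}\ge128\ell^2$ and $2^{\lambda_\ell/2}\ge\lambda_\ell$.

## 3 The Speedup for Edge Coloring

In this section we prove Theorem 1.1. Section 3.1 defines a sequence of coloring problems with growing palettes. Section 3.2 shows that each of them solves the eliminated version of its predecessor, and that the last one is trivial. Section 3.3 lifts solutions back to the first problem. Section 3.4 reduces the palette to $(2+\varepsilon)\Delta$.

In Sections 3.1–3.3, we fix integers $r\ge2$ and $\ell\ge4r$, and integers $\lambda,D,C$ satisfying (2.1). We also fix a hypergraph of rank at most $r$ and maximum degree at most $D$. We call $\Pi(m,X)$ *light* if
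$$\sum_{v\in e}|X_{v,e}|\le\Big(1-\frac{3r}{\ell}\Big)m\qquad\text{for every edge }e. \tag{3.1}$$
Our goal is to solve a light problem $\Pi(C,X)$ under the assumption that
$$\lambda\ge\ell^2,\quad\text{or all sets }X_h\text{ are empty.} \tag{3.2}$$

### 3.1 The Problem Sequence

We begin with the problem produced by one step of round elimination.

**Definition 3.1** ($\Pi^*(m,X)$). Each node $v$ assigns to each of its half-edges $h$ a family $\mathcal F_h$ of subsets of $[m]\setminus X_h$, subject to two constraints.

1. *Node constraint.* For every node $v$, there are pairwise disjoint sets $P_{v,e}\in\mathcal F_{v,e}$, one for each $e\ni v$.
2. *Edge constraint.* For every edge $e$ and every choice of sets $P_{v,e}\in\mathcal F_{v,e}$, one for each $v\in e$, the chosen sets have a common element.

For graphs, this is $\mathcal R(\overline{\mathcal R}(\Pi(m,X)))$ in the notation of [15], with empty sets discarded. We will only use the definition given here.

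Next we choose the palettes. Let $q^*$ be the smallest positive integer with
$$2^{q^*}\ge N\,(Cq^*)^r. \tag{3.3}$$
Then $q^*=O(\log N+r\log(rC))$. Put $q_0=1$ and $q_{j+1}=\min\{2^{q_j},q^*\}$. Let $T=\log^* q^*+1$, so that $q_{T-1}=q^*$. Define
$$m_j=Cq_j\quad(0\le j<T),\qquad m_T=C2^{q^*}.$$
For every $j<T$ we have $m_j\le m_{j+1}\le C2^{q_j}$. Lemma 2.3 therefore gives each $a\in[m_{j+1}]$ a word $w_j(a)$ over $[m_j]$, of length $s_j=\ell\lambda q_j$.

Finally, we define the inputs. Put $X^0=X$, and let
$$X_h^{j+1}=\{a\in[m_{j+1}]: a\text{ is }X_h^j\text{-heavy with respect to }w_j\}.$$
The node of $h$ can compute all of these sets on its own. Our problem sequence is $\Pi_j=\Pi(m_j,X^j)$ for $0\le j\le T$.

We have
$$|X_h^{j+1}|\le m_j/\ell\qquad\text{for all }h\text{ and }j<T. \tag{3.4}$$
In the first case of (3.2), this is property 2 of Lemma 2.3. In the second case, all sets $X^j_h$ are empty, because no element is $\emptyset$-heavy. Since $m_j\le m_{j+1}$ and $r/\ell\le1-3r/\ell$, it follows that every $\Pi_j$ is light.

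### 3.2 From Harder to Easier Problems

The following lemma is the main step. It says that eliminating a round from $\Pi_j$ leaves a problem that is no harder than $\Pi_{j+1}$.

**Lemma 3.2.** *For $0\le j<T$, a solution of $\Pi_{j+1}$ can be turned into a solution of $\Pi^*(m_j,X^j)$ without communication.*

*Proof.* Write $m,s,w$ for $m_j,s_j,w_j$, and let $a_e$ be the given color of the edge $e$. We say that a set $P$ *misses* a position of a word if the letter at that position is not in $P$.

For $h=(v,e)$, let $\mathcal F_h$ consist of all sets $P$ of letters of $w(a_e)$ that are disjoint from $X^j_h$ and miss at most
$$\Big(\frac{|X^j_h|}{m}+\frac2\ell\Big)s$$
positions of $w(a_e)$.

We first check the edge constraint. Take one set from $\mathcal F_{v,e}$ for each $v\in e$. Since $\Pi_j$ is light, these sets together miss at most $(1-3r/\ell+2r/\ell)s<s$ positions. The letter at any remaining position belongs to all of them.

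We now check the node constraint at $v$. The colors $a_e$ with $e\ni v$ are distinct, and there are at most $D$ of them. Let $t=(1-1/\ell)s$, which is an integer. By property 1 of Lemma 2.3, the words of any $i$ of these edges contain at least $ti$ distinct letters. Apply Hall's theorem to $t$ copies of each edge. This gives pairwise disjoint sets $Q_e$, where $Q_e$ consists of $t$ distinct letters of $w(a_e)$. In particular, $Q_e$ misses at most $s/\ell$ positions of $w(a_e)$.

Put $P_{v,e}=Q_e\setminus X^j_{v,e}$. The given coloring solves $\Pi_{j+1}$, so $a_e$ is not $X^j_{v,e}$-heavy. Removing $X^j_{v,e}$ therefore adds at most $(|X^j_{v,e}|/m+1/\ell)s$ missed positions. Hence $P_{v,e}\in\mathcal F_{v,e}$, and these sets are pairwise disjoint. ∎

In the last problem, each edge can have a private block of colors. It only has to find one that none of its nodes forbids.

**Lemma 3.3.** *The problem $\Pi_T$ can be solved in one exchange.*

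*Proof.* Let $b=m_{T-1}=Cq^*$. By (3.3), we can fix an injection $\iota\colon[N]\times[b]^r\to[m_T]$.

Let $v$ be the $i$-th node of an edge $e$. Each color of the form $\iota(\mathrm{id}(e),y)$ in $X^T_{v,e}$ rules out one value of $[b]$, namely $y_i$. By (3.4), fewer than $b$ values are ruled out. The node $v$ sends a remaining value $x_i$ to $e$.

The edge sets any unused coordinates to $1$ and takes the color $\iota(\mathrm{id}(e),x)$. By the choice of the coordinates, no node of $e$ forbids this color. Different edges get different colors, because their identifiers differ. ∎

### 3.3 From Easier to Harder Problems

The lifting step is the counterpart of [15, Lemma 3.9].

**Lemma 3.4.** *A solution of $\Pi^*(m,X)$ can be turned into a solution of $\Pi(m,X)$ in one exchange.*

*Proof.* Each node $v$ picks pairwise disjoint sets $P_{v,e}\in\mathcal F_{v,e}$ and sends $P_{v,e}$ to $e$. Each edge takes the smallest color common to the sets that it receives. Such a color exists by the edge constraint.

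The color of $e$ lies in $P_{v,e}$ for each $v\in e$, so it is not forbidden. Two edges at $v$ take their colors from disjoint sets, so the coloring is proper. ∎

**Proposition 3.5.** *Under (2.1) and (3.2), a light problem $\Pi(C,X)$ can be solved in $\log^* n+O(1)$ exchanges. For $r=2$, the messages have $O(\ell\lambda\log n)$ bits.*

*Proof.* Solve $\Pi_T$ by Lemma 3.3. Then apply Lemmas 3.2 and 3.4 for $j=T-1,\dots,0$. This takes $T+1=\log^* q^*+2$ exchanges, and $q^*\le\operatorname{poly}(n)$.

For $r=2$ we have $q^*=O(\log n)$, so all colors and coordinates have $O(\log n)$ bits. Each set $P_{v,e}$ consists of letters of $w_j(a_e)$, a word that the recipient knows. It can therefore be sent as a mask of $s_j\le\ell\lambda q^*$ bits. ∎

### 3.4 Proving the Bound

We prove the main theorem in a form that also allows lists. The list of an edge is known to its nodes.

**Theorem 3.6** (Formal version of Theorem 1.1). *Let $r\ge2$ and $0<\eta\le1$. Consider a hypergraph of rank at most $r$ in which each edge has a list $L(e)\subseteq[C]$ with*
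$$|L(e)|\ge\deg(e)+\eta C.$$
*A proper edge coloring from these lists can be computed deterministically in $O(r^6\log r\cdot\eta^{-4}\log^* n)$ rounds. In graphs, the messages have $O(\eta^{-4}\log n)$ bits.*

*In particular, for fixed $\varepsilon>0$, a $\lfloor(2+\varepsilon)\Delta\rfloor$-edge coloring of a graph can be computed in $O(\log^* n)$ rounds of CONGEST.*

*Proof.* Every edge has $\deg(e)<C$, so every node has degree at most $C$.

We first compute an auxiliary coloring. Apply Proposition 3.5 with $\ell=4r$, with $\lambda=\lambda_{4r}$, with degree bound $C$, and with no forbidden colors. This gives a proper edge coloring with
$$C'=8(4r)^2\lambda_{4r}\,C=O(r^2\log r\cdot C)$$
colors.

Now put $\ell=\lceil4r/\eta\rceil$ and $D=\max\{1,\lfloor C/(8\ell^4)\rfloor\}$. Split $[C']$ into intervals of length $D$, the last of which may be shorter. Group the edges into classes according to the interval that contains their auxiliary color. Each class has maximum degree at most $D$. Since $D\ge C/(16\ell^4)$, there are $O(\ell^4r^2\log r)$ classes.

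We give the classes their final colors one after another. For an edge $e$ of the current class and $v\in e$, let $X_{v,e}$ be the set of final colors already used at $v$. The first node of $e$ also adds $[C]\setminus L(e)$ to its set. Then
$$\sum_{v\in e}|X_{v,e}|\le\deg(e)+C-|L(e)|\le(1-\eta)C\le\Big(1-\frac{3r}{\ell}\Big)C.$$
Thus $\Pi(C,X)$ is light on the current class. Any solution of it extends the partial coloring properly and respects the lists.

If $C\ge8\ell^4$, then $C\ge8\ell^4D$, and we solve $\Pi(C,X)$ by Proposition 3.5 with $\lambda=\ell^2$. Otherwise $D=1$, so the class is a matching. In that case the nodes send their forbidden sets as masks of $C<8\ell^4$ bits, and each edge takes a color outside their union. The bounds on time and message size follow.

For the last statement, let $C=\lfloor(2+\varepsilon)\Delta\rfloor$ and $L(e)=[C]$. Then $C\ge(2+\varepsilon)(\Delta-1)$, so $\deg(e)\le2C/(2+\varepsilon)$. We may therefore take $\eta=\varepsilon/(2+\varepsilon)$. ∎

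## 4 The Lower Bound for Large Degrees

We now use round elimination in the other direction.

**Theorem 4.1** (Formal version of Theorem 1.3). *Fix an integer $K\ge1$, and let $n$ be sufficiently large. For every $2\le\Delta\le n^{1/\log\log n}$, a deterministic LOCAL algorithm that computes a $K\Delta$-edge coloring of all $n$-node graphs of maximum degree at most $\Delta$ needs more than $\frac1{10}\log^* n$ rounds.*

Let $C=K\Delta$. A *$k$-junta* is a monotone function $f\colon2^{[C]}\to\{0,1\}$ whose value depends only on the intersection of its argument with a fixed set of at most $k$ colors. Its *dual* is the $k$-junta $f^*(Y)=1-f([C]\setminus Y)$. Note that $f^{**}=f$, and that $f\le g$ implies $g^*\le f^*$.

**Definition 4.2** ($\Gamma(k,\beta)$). Each half-edge $(v,e)$ receives a $k$-junta $f_{v,e}$. The two functions on an edge must be dual to each other, and every node $v$ must satisfy
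$$\sum_{e\ni v}f_{v,e}(Y)\le|Y|+\beta\Delta\qquad\text{for all }Y\subseteq[C]. \tag{4.1}$$

A proper edge coloring solves $\Gamma(k,0)$ for every $k\ge1$. Indeed, on both halves of an edge of color $c$, we can use the function that tests whether $c\in Y$.

The next lemma keeps the labels small. Its proof uses the sunflower lemma [11]: among more than $i!\,(p-1)^i$ distinct sets of size $i$, there are $p$ sets whose pairwise intersections all equal one set, called the *kernel*.

**Lemma 4.3.** *Let $k\ge16$, and let $g$ be a pointwise maximum of $k$-juntas. Let $S=S_1\cup\dots\cup S_k$, where each color belongs to each $S_i$ independently with probability $k^{-2}$. Then there is a $2^{2^k}$-junta $g'\ge g$ such that*
$$g'(Y)\le\mathbb E[g(Y\cup S)]+1/k\qquad\text{for all }Y\subseteq[C].$$

*Proof.* For $0\le j\le k$, call a set $Z$ of size $k-j$ *rich* if
$$\Pr[g(Z\cup S_1\cup\dots\cup S_j)=0]\le j/k^2 .$$
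Let $g'(Y)=1$ exactly when $Y$ contains a rich set. The stated inequality follows from the monotonicity of $g$. If $g(Y)=1$, then $Y$ contains a set $Z$ with $|Z|\le k$ and $g(Z)=1$. This set is rich, so $g'\ge g$.

It remains to count the colors that occur in inclusion-minimal rich sets. Let $p=k^{2k+2}$, and suppose that $p$ such sets of the same size $i$ form a sunflower with kernel $W$. Then $|W|<i$, and the parts of these sets outside $W$ are disjoint. The probability that $S_1$ contains none of these parts is at most
$$(1-k^{-2k})^p\le \mathrm e^{-k^2}\le k^{-2}.$$
If $S_1$ does contain one, then $W\cup S_1$ contains a rich set of size $i$. Using $S_2,\dots,S_{k-i+1}$ for that set, we get
$$\Pr[g(W\cup S_1\cup\dots\cup S_{k-i+1})=0]\le(k-i+1)/k^2 .$$
Since $k-i+1\le k-|W|$, the set $W$ is rich. This contradicts minimality.

Hence there are at most $(kp)^k$ minimal rich sets of each size. So $g'$ depends on at most $k^2(kp)^k=k^{2k^2+3k+2}\le2^{2^k}$ colors. ∎

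Let $H$ be a bipartite graph with fixed identifiers. An *input* is a spanning subgraph $G\subseteq H$ of maximum degree at most $\Delta$. Let $B_t^G(u)$ be the set of edges that lie on paths in $G$ of length at most $t$ starting at $u$.

A *radius-$t$ rule* designates one side of $H$ as active. It labels both halves of each edge $e$ of $G$ as a function of $e$ and $B^G_t(u)$, where $u$ is the active endpoint of $e$. In particular, a radius-$0$ rule is a fixed labeling of $H$.

**Lemma 4.4.** *Let $t\ge1$ and $k\ge16$, and let $H$ have girth greater than $2t+2$. If a radius-$t$ rule solves $\Gamma(k,\beta)$ on all inputs, then a radius-$(t-1)$ rule solves $\Gamma\big(2^{2^k},\,\beta+(K+1)/k\big)$ on all inputs.*

*Proof.* The new rule makes the other side active. Let $e=\{u,v\}$ be an edge of an input $G$, where $v$ is newly active. Call a function *possible* for $e$ if the old rule puts it on $(v,e)$ in some input $G'$ that contains $e$ and satisfies $B^{G'}_{t-1}(v)=B^G_{t-1}(v)$. Let $g_e$ be the maximum of the possible functions, and let $g_e'$ be given by Lemma 4.3. The new rule puts $g'_e$ on $(v,e)$ and its dual on $(u,e)$.

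The old label of $(v,e)$ in $G$ is possible, so it is at most $g'_e$. The new label of $(u,e)$ is therefore at most its old label. Hence (4.1) still holds at every previously active node.

Now consider $v$, with incident edges $e_i=\{u_i,v\}$ in $G$. We claim that any choice of one possible function for each $e_i$ occurs in a single input. Let $G_i$ be an input that witnesses the choice for $e_i$. Let $G^*$ be the union, over all $i$, of the edge $e_i$ and all paths in $G_i$ of length at most $t$ that start at $u_i$ and avoid $v$.

By the girth assumption, these branches meet only at $v$, so $G^*$ is an input. Each branch agrees with $G$ on paths of length at most $t-1$ from $v$, and so does each $G_i$. It follows that $B_t^{G^*}(u_i)=B_t^{G_i}(u_i)$ for every $i$, which proves the claim.

For a given $Y$, choose for each edge a possible function that attains $g_e(Y)$. The claim and the correctness of the old rule give $\sum_{e\ni v}g_e(Y)\le|Y|+\beta\Delta$. Since $\mathbb E|S|\le C/k$, Lemma 4.3 yields
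$$\sum_{e\ni v}g'_e(Y)\le\mathbb E|Y\cup S|+\beta\Delta+\frac\Delta k\le|Y|+\Big(\beta+\frac{K+1}{k}\Big)\Delta. \qquad ∎$$

*Proof of Theorem 4.1.* Suppose that an algorithm runs in $T=\lfloor\frac1{10}\log^* n\rfloor$ rounds. Define
$$k_0=8(K+1),\qquad k_{j+1}=2^{2^{k_j}},\qquad k=k_{T+1}.$$
Then $\log^* k\le\frac15\log^* n+O(1)$ and $\sum_j(K+1)/k_j\le1/4$.

First suppose that $\Delta<2k$. Run the algorithm on an oriented $n$-cycle, and give each node the color of its outgoing edge. This is a proper vertex coloring with $C$ colors. Linial's bound [17] says that it requires $2T\ge\log^* n-\log^* C-O(1)$. This is false for large $n$, because $\log^* C\le\frac15\log^* n+O(1)$.

Now suppose that $\Delta\ge2k$. There are at most $F=C^k2^{2^k}$ different $k$-juntas. Put $d=2\Delta F$. By [12], there are $d$-regular graphs of girth at least $\gamma$ on $d^{O(\gamma)}$ nodes. Taking a bipartite double cover, we obtain a $d$-regular bipartite graph $H$ of girth greater than $2T+4$ with
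$$\log|V(H)|=O\big(T(k\log C+2^k)\big)=o(\log n).$$
The last step uses $2^k\le\log\log\log n$ and $\log\Delta\le\log n/\log\log n$. We can thus pad every input to $n$ nodes by adding isolated nodes.

Order the ports of each node by the identifiers of its neighbors. The algorithm then gives a radius-$(T+1)$ rule for $\Gamma(k_0,0)$. Applying Lemma 4.4 a total of $T+1$ times gives a radius-$0$ rule for $\Gamma(k,1/4)$, that is, a fixed labeling of $H$.

Let $f$ be a $k$-junta that is not identically zero. Then $f(Y)=1$ for some $Y$ with $|Y|\le k$. If $f$ appeared on $\Delta$ half-edges of one node, the star formed by those edges would violate (4.1), since $k+\Delta/4<\Delta$. So at each node, fewer than $\Delta F=d/2$ half-edges carry a nonzero function.

However, the dual of the zero function is the constant one. Every edge therefore carries a nonzero function on at least one half, which accounts for at least half of all half-edges. This is a contradiction. ∎

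## 5 Speedup in Hypergraphs

Section 3 was written for arbitrary rank, so it only remains to choose the parameters.

**Theorem 5.1** (Formal version of Theorem 1.4). *Consider hypergraphs of rank at most $r$ and maximum degree at most $\Delta$, where $2\le r,\Delta\le n$. A proper edge coloring can be computed deterministically in $O(\log^* n)$ rounds of LOCAL*

1. *with $\lfloor(r+\varepsilon)\Delta\rfloor$ colors, if $r$ and $\varepsilon>0$ are fixed;*
2. *with $O(r^2\log r\cdot\Delta)$ colors, where neither hidden constant depends on $r$ or $\Delta$.*

*Proof.* For the first statement, let $C=\lfloor(r+\varepsilon)\Delta\rfloor\ge(r+\varepsilon)(\Delta-1)$. Then $\deg(e)\le rC/(r+\varepsilon)$, so Theorem 3.6 applies with $L(e)=[C]$ and $\eta=\varepsilon/(r+\varepsilon)$.

For the second statement, apply Proposition 3.5 with no forbidden colors and with $\ell=4r$, $\lambda=\lambda_\ell$, $D=\Delta$, and $C=8\ell^2\lambda\Delta$. ∎

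A *distance-2 coloring* of a graph gives different colors to any two nodes at distance at most $2$.

**Corollary 5.2.** *For $\Delta\ge2$, a distance-2 coloring with $O(\Delta^3\log\Delta)$ colors can be computed deterministically in $O(\log^* n)$ rounds of LOCAL.*

*Proof.* Form the hypergraph that has one edge for each node $v$, namely the closed neighborhood of $v$. Its rank and maximum degree are at most $\Delta+1$. Two of its edges intersect exactly when the corresponding nodes are at distance at most $2$. Each node simulates its own hyperedge, so an exchange takes two rounds. The claim follows from the second part of Theorem 5.1. ∎
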